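\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\dias}{\operatorname{dias}}
\newcommand{\diam}{\operatorname{Diam}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\bt}{b^{(2)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{HM}{Heintze--Margulis Theorem}
\newtheorem*{TCer}{Theorem 1.2 in \cite{Cer}}
\newtheorem*{LA}{Lemma A}
\newtheorem*{LB}{Lemma B}
\newtheorem*{LC}{Lemma C}
\newtheorem*{FT}{Finiteness Theorem}
\newtheorem*{SE}{Systole estimate}
\newtheorem*{GT}{Gap Theorem}
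\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Entropy, diameter and finiteness of aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in each dimension, closed aspherical Riemannian manifolds with non-zero Euler characteristic, bounded entropy and bounded diameter fall into finitely many homotopy types, and we bound their systole from below. Nothing is assumed about the curvature or about the algebraic structure of the fundamental group. Both results follow from an inequality relating the $L^2$-Betti numbers, the entropy and the number of short loops. A second inequality, with the volume in place of the $L^2$-Betti numbers, covers arbitrary metrics on manifolds which admit negative curvature. Examples show that the hypotheses are needed and that the bounds have the right order of growth.
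\end{abstract}

\maketitle

\section{Introduction}

The model for this paper is the following classical result (see \cite{BGS}, and \cite[\S1]{BCGS2} for its history).

\begin{HM}
Closed Riemannian $n$-manifolds, $n\geq2$, with sectional curvature in $[-1,0)$ and diameter at most $D$ have systole bounded below in terms of $n$ and $D$, and belong to finitely many homotopy types.
\end{HM}

Here the systole $\sys\pi_1(X)$ is the least length of a non-contractible loop in $X$. Besson, Courtois and Gallot \cite{BCG} proposed to replace the lower curvature bound by an upper bound on the volume entropy $\Ent(X)$, and the sign of the curvature by a topological hypothesis. For free products this was done by Cerocchi:

\begin{TCer}
Let $X$ be a compact Riemannian manifold with $\Ent(X)\leq H$ and $\diam(X)\leq D$. If $\pi_1(X)$ is a torsion-free, nontrivial free product, then
$$\sys\pi_1(X)\geq\frac1H\log\left(1+\frac4{e^{2HD}-1}\right).$$
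\end{TCer}

Finiteness theorems under the same two bounds were later obtained by Cerocchi and Sambusetti \cite{CS} for groups with an acylindrical splitting, and by Besson, Courtois, Gallot and Sambusetti \cite{BCGS1,BCGS2} for groups acting on a $\delta$-hyperbolic space. These results use an action on a tree or on a hyperbolic space, and they depend on the acylindricity constant or on $\delta$. For CAT(0) spaces with a packing condition see \cite{CaS}.

We show that a single numerical condition can replace this structure. In what follows a \emph{polyhedron} is a finite connected simplicial complex with a length metric inducing its topology. Every compact connected Riemannian manifold is one.

\begin{FT}
For every $n$ and $C$ there are only finitely many homotopy types of aspherical polyhedra $X$ of dimension at most $n$ such that
$$\chi(X)\neq0\qquad\text{and}\qquad\Ent(X)\cdot\diam(X)\leq C.$$
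\end{FT}

\begin{SE}
Let $H,D>0$ and let $X$ be a non-contractible aspherical polyhedron of dimension $n$, with $\Ent(X)\leq H$ and $\diam(X)\leq D$. Then
$$\sys\pi_1(X)\geq\frac{|\chi(X)|}{2e(n+1)}\cdot\frac{e^{-2(n+1)HD}}{H}.$$
\end{SE}

\begin{GT}
A non-contractible aspherical polyhedron $X$, of any dimension, with $\chi(X)\neq0$ satisfies
$$\Ent(X)\cdot\diam(X)\geq\frac{\log2}{4}.$$
\end{GT}

These statements come from a bound on the number of short loops. Let $N(x,R)$ be the number of elements of $\pi_1(X,x)$ represented by a loop of length at most $R$, and let $\bt_k(\Gamma)$ be the $k$-th $L^2$-Betti number of a group $\Gamma$. Our two main inequalities are the following.

\begin{thm}\label{MT1}
Let $k\geq1$ and let $X$ be a polyhedron with $\Ent(X)\leq H$ and $\pi_j(X)=0$ for $2\leq j\leq k-1$. Suppose that $X$ is covered by the closed balls of radius $r$ centred at $x_1,\dots,x_m$. Then, for every $R\geq0$,
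$$\bt_k(\pi_1(X))\leq\Lambda(\Lambda-1)^k\sum_{i=1}^m\frac1{N(x_i,R)},\qquad\text{where }\Lambda=e^{2H(r+R)}.$$
In particular, if $\diam(X)\leq D$, then at every point $x$
$$\bt_k(\pi_1(X))\cdot N(x,R)\leq e^{2(k+1)H(R+D)}.$$
\end{thm}

For $k=1,2$ the hypothesis on the homotopy groups is empty.

\begin{thm}\label{MT2}
Let $(X,g)$ be a closed connected Riemannian $n$-manifold, $n\geq2$, and let $H$, $r$, $x_i$, $R$, $\Lambda$ be as above, with respect to $g$. If $X$ carries another metric $g_0$ with sectional curvature at most $-1$, then
$$\Vol(X,g_0)\leq\frac{\pi}{(n-1)!}\,\Lambda(\Lambda-1)^n\sum_{i=1}^m\frac1{N(x_i,R)}.$$
\end{thm}

A torsion-free nontrivial free product has $\bt_1\geq1$. The case $k=1$ of Theorem \ref{MT1} therefore recovers the estimate of \cite{Cer}, with worse constants, and extends it to every torsion-free fundamental group with $\bt_1>0$.

Cerocchi and Sambusetti ask in the introduction of \cite{CS} whether finiteness holds for all closed negatively curved manifolds with bounded entropy and diameter. We obtain it, up to homotopy, in dimension $4$, and in each dimension for K\"ahler manifolds and for manifolds of given pinching. In these cases the bounds may refer to a metric of arbitrary curvature (Corollary \ref{negative}).

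The proofs do not construct free subgroups. We divide the universal covering into random Voronoi cells, one for each orbit point. The entropy controls how many cells meet a given ball, regardless of how many orbit points the ball contains. Each simplex of the nerve is seen from many orbit points if there are many short loops, so the nerve then has few simplices per fundamental domain. On the other hand it must have enough simplices to carry the $L^2$-homology.

Several ingredients are borrowed. The weights $e^{-sd}$ with $s>\Ent(X)$ are those of \cite{Gro82} and \cite{BCG95}. Partitions defined by exponential random variables come from computer science \cite{BNS,MPX}. The idea of bounding $L^2$-Betti numbers by the size of a random nerve goes back to Gromov \cite{Gro99}; it was carried out by Sauer \cite{Sau}, using \cite{Gab}, to obtain bounds by the volume under a lower Ricci bound. In degree one, Lyons, Pichot and Vassout \cite{LPV} proved that $\bt_1>0$ implies uniform non-amenability. What we add is the factor $1/N(x_i,R)$, obtained from the entropy alone, and it is this factor which gives finiteness.

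Section 2 fixes the notation. Theorem \ref{MT1} is proved in Section 3, except for a homological lemma which is proved in the Appendix. Section 4 contains the proof of Theorem \ref{MT2} and the applications, and Section 5 discusses the hypotheses.

\section{Notations and background}

Throughout, $X$ is a polyhedron and $Y\to X$ is a connected regular covering with deck group $\Gamma$ and lifted length metric $d$. Except in Corollary \ref{entcard}, we shall apply the results to the universal covering. We fix a point $o\in Y$.

\begin{defn}
If $y\in Y$ lies over $x\in X$, we put
$$N(x,R)=\#\{\gamma\in\Gamma\;|\;d(y,\gamma y)\leq R\}.$$
The \emph{entropy} of the covering is $\limsup_{R\to\infty}\frac1R\log N(x,R)$. For the universal covering it is denoted $\Ent(X)$.
\end{defn}

The entropy does not depend on $x$, and for a compact Riemannian manifold $\Ent(X)$ is the volume entropy. We only use the following property: if $s$ is larger than the entropy, then
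\begin{equation}\label{poincare}
\sum_{a\in\Gamma}e^{-s\,d(y,ao)}<\infty\qquad\text{for every }y\in Y.
\end{equation}

Triangulations of $Y$ are always lifted from $X$. After repeated barycentric subdivision their simplices have arbitrarily small diameter. The group $\Gamma$ acts freely on the simplices. We denote by $V$ the set of vertices, and by $F_k$ a finite set of representatives for the orbits of $k$-simplices.

Let $C_k(Y)$ be the space of finite oriented $k$-chains with real coefficients, let $Z_k\subset C_k(Y)$ be the subspace of cycles, and let $\ell^2C_k(Y)$ be the completion of $C_k(Y)$ in which the simplices are orthonormal. We put
$$\mathcal H_k=\{\alpha\in\ell^2C_k(Y)\;|\;\partial\alpha=0,\ \alpha\perp Z_k\},$$
and we denote by $P$ the orthogonal projection onto $\mathcal H_k$. We need three standard facts on $L^2$-Betti numbers (see \cite{CG} and \cite[Chapters 1 and 6]{Luc}).

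\begin{itemize}
\item[(a)] If $Y$ is $(k-1)$-connected, then $\bt_k(\Gamma)=\sum_{\sigma\in F_k}\langle P\sigma,\sigma\rangle$.
\item[(b)] If $X$ is aspherical, non-contractible and of dimension at most $n$, then $\pi_1(X)$ is infinite and torsion-free, and $\chi(X)=\sum_{k=1}^n(-1)^k\bt_k(\pi_1(X))$.
\item[(c)] $\bt_1(A*B)\geq1-1/|A|-1/|B|$.
\end{itemize}

To obtain (a) from the definition in \cite{CG}, make $Y$ contractible by attaching free orbits of cells of dimension at least $k+1$. The cocompact subcomplexes containing $Y$ all have the same $k$-skeleton, and their $k$-boundaries exhaust $Z_k$. Hence their $k$-th $L^2$-Betti numbers decrease to the von Neumann dimension of $\mathcal H_k$.

Let $\Omega=(0,\infty)^\Gamma$, with the probability measure for which the coordinates $\omega_a$ are independent and $\Prob(\omega_a>t)=e^{-t}$. The group $\Gamma$ acts by $(\gamma\omega)_a=\omega_{\gamma^{-1}a}$ and preserves this measure. We discard invariant null sets freely and often omit $\omega$ from the notation. We shall use the simplest form of the mass transport principle \cite{BLPS}.

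\begin{lem}\label{MTP}
Let $f:\Omega\times\Gamma\times\Gamma\to[0,\infty]$ be measurable and satisfy $f(\gamma\omega,\gamma a,\gamma b)=f(\omega,a,b)$. Then
$$\E\sum_{b\in\Gamma}f(\id,b)=\E\sum_{a\in\Gamma}f(a,\id).$$
\end{lem}

\noindent\textbf{Proof.} By invariance, $\E f(\id,b)=\E f(b^{-1},\id)$. Sum over $b$. $\Box$

\begin{defn}
A \emph{labelling} is a measurable map $w:\Omega\times V\to\Gamma$ such that $w(\gamma\omega,\gamma v)=\gamma\,w(\omega,v)$. It is \emph{bounded} if $d(v,w(v)o)$ is bounded independently of $\omega$ and $v$. For a simplex $\sigma$, let $w(\sigma)\subset\Gamma$ be the set of labels of its vertices. We define the random set
$$\mathcal N_k(w)=\{w(\sigma)\;|\;\sigma\text{ is a $k$-simplex and }\#w(\sigma)=k+1\}$$
and its \emph{density}
$$\delta_k(w)=\frac1{k+1}\,\E\,\#\{\tau\in\mathcal N_k(w)\;|\;\id\in\tau\}.$$
\end{defn}

A set $\tau$ is counted only once, however many simplices carry it.

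\section{Proof of Theorem \ref{MT1}}

The proof has two parts:
\begin{itemize}
\item[i)] the entropy bound provides bounded labellings of small density;
\item[ii)] every bounded labelling has $\delta_k\geq\bt_k(\Gamma)$.
\end{itemize}
The first part uses no assumption on the topology of $Y$. We suppose that the covering has entropy at most $H$, and that $r$, $x_i$, $R$ and $\Lambda$ are as in the theorem. We choose lifts $y_i\in Y$ of the points $x_i$ and write $N_i=N(x_i,R)$. Every point of $Y$ is within distance $r$ of some point $gy_i$, $g\in\Gamma$.

Fix $s>H$ and $\varepsilon>0$, and take a triangulation whose simplices have diameter at most $\varepsilon$. For $y\in Y$ and $a\in\Gamma$ put
$$t_a(y)=\omega_a\,e^{s\,d(y,ao)}.$$
For fixed $y$ these are independent exponential variables, with rates $\lambda_a=e^{-s\,d(y,ao)}$. By (\ref{poincare}) the sum $Q=\sum_a\lambda_a$ is finite. Since $\sum_a\Prob(t_a(y)\leq T)\leq TQ$ for every $T$, almost surely only finitely many $t_a(y)$ lie below any given level. Hence the minimum of $a\mapsto t_a(y)$ is almost surely attained at a unique element, which we call $w(y)$. Only countably many points $y$ will be used. Restricted to $V$, the map $w$ is a labelling.

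For $L\geq1$ we also consider the set of near-minimizers
$$W(y,L)=\{a\in\Gamma\;|\;t_a(y)\leq L\,t_{w(y)}(y)\}.$$

\subsection{Three Lemmas} The first lemma bounds the size of this set. The essential point is that $Q$, over which we have no control, does not appear.

\begin{LA}
For every $y\in Y$ and $L\geq1$,
$$\E\binom{\#W(y,L)}{k+1}\leq L(L-1)^k.$$
\end{LA}

\noindent\textbf{Proof.} Let $a\in\Gamma$ and let $B\subset\Gamma\setminus\{a\}$ have $j$ elements. We integrate over the value $t$ of $t_a(y)$. The event that $w(y)=a$ and $B\subset W(y,L)$ requires $t_b(y)\in(t,Lt]$ for $b\in B$, and $t_c(y)>t$ for all other $c\neq a$. Its probability is therefore
$$\int_0^\infty\lambda_ae^{-Qt}\prod_{b\in B}\left(1-e^{-\lambda_b(L-1)t}\right)dt\;\leq\;\frac{j!\,(L-1)^j}{Q^{j+1}}\,\lambda_a\prod_{b\in B}\lambda_b,$$
where we used $1-e^{-u}\leq u$. The sum of $\prod_{b\in B}\lambda_b$ over all $j$-element sets is at most $Q^j/j!$. Summing over $B$ and $a$ gives
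$$\E\binom{\#W(y,L)-1}{j}\leq(L-1)^j.$$
By Pascal's rule, the expectation in the statement is at most $(L-1)^k+(L-1)^{k+1}=L(L-1)^k$. $\Box$

\begin{LB}
If $d(y,z)\leq\rho$, then $w(y)\in W(z,e^{2s\rho})$.
\end{LB}

\noindent\textbf{Proof.} By the triangle inequality, $t_a(y)$ and $t_a(z)$ differ by a factor at most $e^{s\rho}$, for every $a$. Thus
$$t_{w(y)}(z)\leq e^{s\rho}\,t_{w(y)}(y)\leq e^{s\rho}\,t_{w(z)}(y)\leq e^{2s\rho}\,t_{w(z)}(z).\quad\Box$$

\begin{LC}
Let $L=e^{2s(r+R+\varepsilon)}$. Then
$$\delta_k(w)\leq L(L-1)^k\sum_{i=1}^m\frac1{N_i}.$$
\end{LC}

\noindent\textbf{Proof.} Let $\tau=w(\sigma)\in\mathcal N_k(w)$. Choose $i$ and $g\in\Gamma$ such that $gy_i$ is within distance $r$ of a vertex of $\sigma$. There are $N_i$ elements $h$ with $d(y_i,hy_i)\leq R$. For each of them, all the vertices of $\sigma$ are within distance $r+R+\varepsilon$ of $ghy_i$, so $\tau\subset W(ghy_i,L)$ by Lemma B. Consequently
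\begin{equation}\label{seen}
\sum_{i=1}^m\frac1{N_i}\,\#\{b\in\Gamma\;|\;\tau\subset W(by_i,L)\}\geq1\qquad\text{for every }\tau\in\mathcal N_k(w).
\end{equation}
We apply Lemma \ref{MTP} to
$$f(a,b)=\frac1{k+1}\sum_{i=1}^m\frac1{N_i}\,\#\{\tau\in\mathcal N_k(w)\;|\;a\in\tau\subset W(by_i,L)\}.$$
By (\ref{seen}) we have $\E\sum_bf(\id,b)\geq\delta_k(w)$. Since every $\tau$ has $k+1$ elements,
$$\sum_af(a,\id)\leq\sum_{i=1}^m\frac1{N_i}\binom{\#W(y_i,L)}{k+1},$$
and Lemma A concludes the proof. $\Box$

\subsection{Bounded labellings}

\begin{prop}\label{small}
For every $\eta>0$ there are a triangulation and a bounded labelling $w'$ such that
$$\delta_k(w')\leq\Lambda(\Lambda-1)^k\sum_{i=1}^m\frac1{N_i}+\eta.$$
\end{prop}

\noindent\textbf{Proof.} The constant $L$ of Lemma C tends to $\Lambda$ as $s\to H$ and $\varepsilon\to0$. We may therefore fix $s$, $\varepsilon$ and the triangulation so that $w$ satisfies the required inequality with $\eta/2$ in place of $\eta$.

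Choose an equivariant map $c:V\to\Gamma$; this is possible because the action on $V$ is free. There are finitely many orbits of vertices, so $d(v,c(v)o)$ is bounded. Given $T>0$, call a vertex $v$ \emph{bad} if $d(v,w(v)o)>T$, and call a simplex bad if it has a bad vertex. Define $w'(v)=c(v)$ if $v$ is bad and $w'(v)=w(v)$ otherwise. Then $w'$ is a bounded labelling.

Every element of $\mathcal N_k(w')\setminus\mathcal N_k(w)$ is $w'(\sigma)$ for some bad $k$-simplex $\sigma$. Lemma \ref{MTP}, applied to
$$f(a,b)=\frac1{k+1}\,\#\{\sigma\in F_k\;|\;b\sigma\text{ is bad and }a\in w'(b\sigma)\},$$
gives
$$\delta_k(w')\leq\delta_k(w)+\sum_{\sigma\in F_k}\Prob(\sigma\text{ is bad}).$$
The set $F_k$ is finite, so the last sum is less than $\eta/2$ for large $T$. $\Box$

\subsection{End of the proof} Let $\Delta$ be the simplicial complex whose simplices are all the non-empty finite subsets of $\Gamma$. For each $\omega$, a labelling $w$ is a simplicial map $Y\to\Delta$, and it induces a map $w_*$ on oriented chains.

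\begin{lem}\label{injective}
Suppose that $Y$ is $(k-1)$-connected and that $w$ is a bounded labelling. For each $\omega$, the map $w_*$ extends to a bounded operator $\ell^2C_k(Y)\to\ell^2C_k(\Delta)$ which is injective on $\mathcal H_k$.
\end{lem}

This follows from the usual construction of chain homotopies; the details are in the Appendix.

\begin{prop}\label{large}
If $Y$ is $(k-1)$-connected, every bounded labelling $w$ satisfies $\bt_k(\Gamma)\leq\delta_k(w)$.
\end{prop}

\noindent\textbf{Proof.} Let $J=w_*P$ and let $U$ be the partial isometry in the polar decomposition of $J$. It is the strong limit of $J(J^*J+1/j)^{-1/2}$ as $j\to\infty$. Hence its matrix entries are measurable in $\omega$, and $U_{\gamma\omega}\,\gamma=\gamma\,U_\omega$. By Lemma \ref{injective} we have $U^*U=P$. The range of $U$ lies in the closed span of the simplices $\tau\in\mathcal N_k(w)$.

For $k$-simplices $\sigma$ of $Y$ and $\tau$ of $\Delta$, put $u(\sigma,\tau)=\langle U\sigma,\tau\rangle^2$. This number does not depend on the orientations and vanishes unless $\tau\in\mathcal N_k(w)$. Moreover
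$$\sum_\tau u(\sigma,\tau)=\langle P\sigma,\sigma\rangle,\qquad\sum_\sigma u(\sigma,\tau)=\|U^*\tau\|^2\leq1.$$
Define
$$f(a,b)=\frac1{k+1}\sum_{\tau\ni a}\ \sum_{\sigma\in F_k}u(b\sigma,\tau).$$
The first formula and property (a) give $\sum_af(a,\id)=\bt_k(\Gamma)$. The second gives $\E\sum_bf(\id,b)\leq\delta_k(w)$. We conclude by Lemma \ref{MTP}. $\Box$

\medskip
Under the hypotheses of Theorem \ref{MT1} the universal covering is $(k-1)$-connected. Propositions \ref{small} and \ref{large}, with $\eta\to0$, prove the first inequality of the theorem. The second is the case $m=1$, $x_1=x$, $r=D$. $\Box$

\begin{rmk}\label{coverings}
We have proved the inequality for $\bt_k(\Gamma)$ and any $(k-1)$-connected regular covering with group $\Gamma$, the entropy and the numbers $N(x_i,R)$ being those of the covering.
\end{rmk}

\section{Proof of Theorem \ref{MT2} and Applications}

\subsection{Proof of Theorem \ref{MT2}} Let $Y$ be the universal covering of $X$. With the lift of $g_0$ it is a Hadamard manifold, whose volume we denote by $\Vol_0$. The \emph{straight simplex} on an ordered tuple of points is defined inductively as the $g_0$-geodesic cone from the last point over the straight simplex on the preceding ones. Its faces are the straight simplices on the subtuples. Since the curvature is at most $-1$, a straight $n$-simplex has volume at most $v_n=\pi/(n-1)!$ (see \cite{IY} and \cite[\S1.2]{Gro82}). Straight simplices of lower dimension have measure zero.

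By Proposition \ref{small}, applied to the metric $g$, it suffices to show that every bounded labelling $w$ satisfies
\begin{equation}\label{volume}
\Vol(X,g_0)\leq v_n\,\delta_n(w).
\end{equation}
Order $\Gamma$ by the values $\omega_a$, which are almost surely distinct. For a finite set $\tau\subset\Gamma$, let $\str(\tau)$ be the straight simplex on the points $ao$, $a\in\tau$, taken in this order. This construction is equivariant in the pair $(\omega,\tau)$, and it defines a continuous map $\str:\Delta\to Y$.

Consider $\varphi=\str\circ\,w:Y\to Y$. The labelling is bounded, the two metrics are bi-Lipschitz equivalent, and $g_0$-balls are convex. Hence $\varphi$ is at bounded distance from the identity. The geodesic homotopy between the two maps is then proper, so $\varphi$ has degree one and is surjective. Thus the simplices $\str(\tau)$, $\tau\in\mathcal N_n(w)$, cover $Y$ up to a null set.

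Let $\mathcal D\subset Y$ be a Borel fundamental domain and put
$$f(a,b)=\frac1{n+1}\sum_{\tau\in\mathcal N_n(w),\ \tau\ni a}\Vol_0\big(\str(\tau)\cap b\mathcal D\big).$$
The covering property gives $\sum_af(a,\id)\geq\Vol(X,g_0)$, while $\E\sum_bf(\id,b)\leq v_n\,\delta_n(w)$. Lemma \ref{MTP} yields (\ref{volume}). $\Box$

\subsection{Applications} It is convenient to treat three situations together. For $k\geq1$ and $\beta>0$, let $\mathfrak M(k,\beta)$ be the class of polyhedra $X$ which satisfy at least one of the following conditions:
\begin{itemize}
\item[(i)] $\pi_j(X)=0$ for $2\leq j\leq k-1$, and $\bt_k(\pi_1(X))\geq\beta$;
\item[(ii)] $X$ is aspherical and $\sum_{j=1}^k\bt_j(\pi_1(X))\geq\beta$;
\item[(iii)] $k\geq2$ and $X$ is a closed Riemannian $k$-manifold which also carries a metric of curvature at most $-1$ and volume at least $\beta v_k$.
\end{itemize}
By property (b), a non-contractible aspherical polyhedron of dimension at most $n$ with $\chi(X)\neq0$ belongs to $\mathfrak M(n,|\chi(X)|)$. Since $\sum_{j=1}^k(\Lambda-1)^j\leq\Lambda^k$, Theorems \ref{MT1} and \ref{MT2} give in all three cases
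\begin{equation}\label{master}
\beta\leq e^{2(k+1)H(r+R)}\sum_{i=1}^m\frac1{N(x_i,R)}.
\end{equation}

Let $l_x(X)$ be the length of the shortest non-contractible loop based at $x$. As in \cite{Cer}, the \emph{diastole} is $\dias(X)=\sup_xl_x(X)$.

\begin{thm}\label{applications}
Let $H>0$ and let $X\in\mathfrak M(k,\beta)$ satisfy $\Ent(X)\leq H$.
\begin{enumerate}
\item If $\diam(X)\leq D$, then $\pi_1(X)$ belongs to a fixed list of at most $M\,2^{M^3}$ groups, where $M=\beta^{-1}e^{6(k+1)HD}$.
\item If $\pi_1(X)$ is torsion-free and $\diam(X)\leq D$, then
$$\sys\pi_1(X)\geq\frac{\beta}{2e(k+1)}\cdot\frac{e^{-2(k+1)HD}}{H}.$$
\item If $\pi_1(X)$ is torsion-free and $X$ is covered by $m$ balls of radius $r$, then
$$\dias(X)\geq\frac{\beta}{2e(k+1)}\cdot\frac{e^{-2(k+1)Hr}}{mH}.$$
\end{enumerate}
\end{thm}

\noindent\textbf{Proof.} (1) Let $\Sigma=\{\gamma\;|\;d(o,\gamma o)\leq2D\}$. Inequality (\ref{master}), with $m=1$, $r=D$ and $R=2D$, gives $\#\Sigma\leq M$. Because the universal covering is a simply connected length space, $\pi_1(X)$ has a presentation with generating set $\Sigma$ and relations of the form $ab=c$, with $a,b,c\in\Sigma$ (see \cite[Proposition 5.28]{Gro99} or \cite[\S2]{BCGS2}). Such a presentation is determined by $\#\Sigma$ and a subset of $\Sigma^3$.

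(2) and (3). The powers of a shortest non-contractible loop at $x$ are pairwise distinct in $\pi_1(X,x)$. Therefore $N(x,R)\geq\lfloor R/l_x(X)\rfloor+1\geq R/l_x(X)$. Taking $R=1/(2(k+1)H)$ in (\ref{master}), we find
$$\sum_{i=1}^ml_{x_i}(X)\geq\frac{\beta}{2e(k+1)}\cdot\frac{e^{-2(k+1)Hr}}{H}.$$
This proves (3). For (2), take $m=1$ and $r=D$; the centre $x_1$ is then arbitrary. $\Box$

\medskip
\noindent\textbf{Proof of the Finiteness Theorem and of the Systole estimate.} We may assume that $X$ is not contractible and that $\chi(X)\neq0$. The Systole estimate is part (2) of Theorem \ref{applications}, with $k=n$ and $\beta=|\chi(X)|$. For finiteness, rescale $X$ to diameter $1$ and apply part (1) with $\beta=1$. Only finitely many fundamental groups occur, and each determines the homotopy type of an aspherical polyhedron. $\Box$

\medskip
\noindent\textbf{Proof of the Gap Theorem.} Suppose that $\Lambda=e^{2\Ent(X)\diam(X)}<\sqrt2$. Apply Theorem \ref{MT1} with $m=1$, $r=\diam(X)$ and $R=0$, and sum over $k$. By property (b),
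$$|\chi(X)|\leq\sum_{k\geq1}\Lambda(\Lambda-1)^k=\frac{\Lambda^2-\Lambda}{2-\Lambda}<1.$$
As $\chi(X)$ is an integer, it vanishes. $\Box$

\begin{rmk}
For closed oriented aspherical manifolds, the signature can replace $\chi(X)$ in these three statements. Indeed, by Atiyah's $L^2$-index theorem \cite{Ati}, its absolute value is at most the middle $L^2$-Betti number.
\end{rmk}

\begin{cor}\label{negative}
Fix $n\geq2$, $a\geq1$ and $C>0$. Each of the following classes contains only finitely many homotopy types of manifolds admitting a Riemannian metric, of any curvature, with $\Ent\cdot\diam\leq C$:
\begin{enumerate}
\item closed $4$-manifolds which admit a metric of negative curvature;
\item closed K\"ahler manifolds of dimension $n$ which admit a Riemannian metric of negative curvature;
\item closed $n$-manifolds which admit a metric with curvature in $[-a^2,-1]$.
\end{enumerate}
\end{cor}

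\noindent\textbf{Proof.} All these manifolds are aspherical. The Euler characteristic is non-zero in case (1) by \cite{Che}, and in case (2) by \cite{Gro91}. In case (3), the classical Margulis Lemma \cite{BGS} bounds the volume of the pinched metric from below in terms of $n$ and $a$. So condition (iii) holds with $\beta=\beta(n,a)$, and Theorem \ref{applications} applies. $\Box$

\medskip
Inequalities between the entropy and the cardinality of a generating set are known for hyperbolic groups \cite{AL} and for acylindrical splittings \cite{CS}. Here is one which holds for all groups.

\begin{cor}\label{entcard}
Let $\Sigma$ be a finite generating set of a group $\Gamma$, and let $h$ be the entropy of the corresponding word metric. Then
$$\bt_1(\Gamma)\cdot\#\Sigma\leq e^{6h}.$$
\end{cor}

\noindent\textbf{Proof.} Let $X$ be a bouquet of circles of length $1$, indexed by $\Sigma$, with vertex $x$. The Cayley graph is a connected regular covering of $X$, with entropy $h$ and $N(x,1)\geq\#\Sigma$. Apply Remark \ref{coverings} with $k=m=1$, $r=1/2$ and $R=1$. $\Box$

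\begin{rmk}
By property (c), a compact manifold whose fundamental group is a torsion-free nontrivial free product lies in $\mathfrak M(1,1)$. Theorem \ref{applications} then gives $\sys\pi_1(X)\geq e^{-4HD}/(4eH)$, whereas the sharp bound of \cite{Cer} decays like $e^{-2HD}$. The diastole bound for free products in \cite{Cer} depends on $H$ alone, while ours also involves the number $m$. We do not know whether $m$ can be removed for aspherical manifolds with $\chi\neq0$. Nor do we know whether the dimension bound can be removed from the Finiteness Theorem, or the pinching from Corollary \ref{negative}(3).
\end{rmk}

\section{Examples and Counterexamples}

Closed hyperbolic surfaces have entropy $1$, arbitrary genus and arbitrarily small systole, so the diameter bound is needed in the Finiteness Theorem and in the Systole estimate. Rescaling them to diameter at most $1$ shows the same for the entropy bound. We now consider the other hypotheses.

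\begin{exmp}[The Euler characteristic]
Let $M_p$ be the circle bundle of Euler number $p\geq1$ over the torus. These manifolds are aspherical, with pairwise non-isomorphic nilpotent fundamental groups. Every metric on $M_p$ has entropy zero and can be rescaled to arbitrarily small diameter. So neither finiteness nor a positive lower bound for the systole holds when $\chi=0$. Products with a fixed hyperbolic surface give examples with exponential growth.
\end{exmp}

\begin{exmp}[Asphericity]
The manifolds $(M_p\times S^1)\#(S^2\times S^2)$ have Euler characteristic $2$, and every metric on them has entropy zero. Thus asphericity cannot be dropped from any of the three named statements of the Introduction.
\end{exmp}

\begin{exmp}[The product $\bt_k\cdot N$]
Let $S$ be a closed hyperbolic surface of genus $2$, and let $X_p=S\times(S^3/\Z_p)$, where the lens space has its round metric. The entropy of $X_p$ is $1$ and its diameter is bounded independently of $p$. We have $\bt_1(\pi_1(X_p))=2/p$ and $N(x,\pi)\geq p$. Hence the positivity of an $L^2$-Betti number does not suffice for finiteness, and the factor $1/N$ in Theorem \ref{MT1} cannot be replaced by a function which decays faster.
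\end{exmp}

\begin{exmp}[The systole decays exponentially]
Let $X$ be a bouquet of two circles, of lengths $l$ and $\varepsilon=\log(1+4/(e^l-1))$. It is aspherical, with $\chi(X)=-1$, and $\Ent(X)=1$ by \cite[Lemma 4.1]{Cer}. Its diameter is $D=(l+\varepsilon)/2$. As $l\to\infty$, its systole $\varepsilon$ is asymptotic to $4e^{-2D}$.
\end{exmp}

\begin{exmp}[The number of homotopy types is doubly exponential]
Let $p\geq4$ and let $G$ be a bipartite graph on $p+p$ vertices with $q\geq p^2/2$ edges. Let $X_G$ be the Salvetti complex of the associated right-angled Artin group, built from unit squares. It is an aspherical $2$-complex with $\chi(X_G)=1-2p+q>0$.

Every point of $X_G$ is within distance $1/\sqrt2$ of the unique vertex, so the diameter is at most $\sqrt2$. On the orbit of a vertex the word metric is at most $\sqrt2\,d$, so $\Ent(X_G)\leq\sqrt2\log(4p)$. Therefore $\Ent(X_G)\cdot\diam(X_G)\leq C$, where $C=2\log(4p)$.

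Non-isomorphic graphs give non-isomorphic groups \cite{Dro}. We obtain at least $2^{p^2-1}/(2p)!$ homotopy types, with $p=e^{C/2}/4$. This number is doubly exponential in $C$, as is the upper bound of Theorem \ref{applications}.
\end{exmp}

\section*{Appendix}

\noindent\textbf{Proof of Lemma \ref{injective}.} Since $Y$ is $(k-1)$-connected, its augmented chain complex is exact in degrees at most $k-1$.

Each $C_j(\Delta)$ is a projective $\R\Gamma$-module. Indeed, antisymmetrization makes it a direct summand of the free module with real basis $\Gamma^{j+1}$. By induction on $j$ there are therefore equivariant maps
$$\psi:C_j(\Delta)\to C_j(Y),\qquad0\leq j\leq k,$$
which commute with $\partial$ and with the augmentation.

Let $Y'$ be the simplicial complex with vertex set $V\times\Gamma$ whose $j$-simplices are the sets $\{(v_0,a_0),\dots,(v_j,a_j)\}$ such that $\{v_0,\dots,v_j\}$ is a $j$-simplex of $Y$. The diagonal action of $\Gamma$ on its simplices is free. The projections $p:Y'\to Y$ and $q:Y'\to\Delta$ are simplicial and equivariant. The map
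$$\theta=p_*-\psi q_*:C_j(Y')\to C_j(Y),\qquad0\leq j\leq k,$$
commutes with $\partial$, and in degree $0$ its values have augmentation zero. Put $T_{-1}=0$. The modules $C_j(Y')$ are free, so we can choose inductively equivariant maps $T_j:C_j(Y')\to C_{j+1}(Y)$, for $0\leq j\leq k-1$, with
$$\partial T_j=\theta-T_{j-1}\partial.$$
At each step this is possible because the right-hand side takes values in the reduced cycles. In degree $k$ the same computation gives $\partial(\theta-T_{k-1}\partial)=0$.

Now fix $\omega$ and consider the simplicial map $\iota:Y\to Y'$, $\iota(v)=(v,w(v))$. It satisfies $p\iota=\id$ and $q\iota=w$. Hence, for every finite $k$-chain $\alpha$, the chain $\alpha-\psi w_*\alpha-T_{k-1}\iota_*\partial\alpha$ belongs to $Z_k$. As $P$ vanishes on $Z_k$,
\begin{equation}\label{homotopy}
P\alpha=P\psi w_*\alpha+PT_{k-1}\iota_*\partial\alpha.
\end{equation}

Since $w$ is bounded, the simplices $\iota(\sigma)$ and $w(\sigma)$ lie in finitely many $\Gamma$-orbits. Identify a finite set $\tau\subset\Gamma$ with the set $\tau o\subset Y$. By the equivariance of $\psi$ and $T_{k-1}$, each of the three maps
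$$w_*,\qquad\psi|_{\operatorname{span}\mathcal N_k(w)},\qquad T_{k-1}\iota_*$$
has bounded matrix entries, which vanish when the two simplices are farther apart than a fixed constant. The action on $Y$ is proper and cocompact, so each row and each column has a bounded number of non-zero entries. The three maps therefore extend to bounded operators between the $\ell^2$-completions, and (\ref{homotopy}) holds for all $\alpha\in\ell^2C_k(Y)$.

For $\alpha\in\mathcal H_k$ we have $P\alpha=\alpha$ and $\partial\alpha=0$, so (\ref{homotopy}) reads $\alpha=P\psi w_*\alpha$. Thus $w_*$ is injective on $\mathcal H_k$. $\Box$

\end{document}
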